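\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\operatorname{SLE}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Past}{\mathsf{Past}}
\newcommand{\Fut}{\mathsf{Fut}}
\newcommand{\Rest}{\mathsf{Rest}}
\title{Bipolar orientations of the square lattice and $\SLE_{12}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the uniformly random bipolar orientation of a fine square grid in a rectilinear polygon has a conformally invariant scaling limit. Its left-most paths to the sink converge uniformly to $\SLE_{4/3}$ flow lines of a Gaussian free field. Its peano curve, parametrized by area, converges in $L^p$ to a space-filling $\SLE_{12}$. These are the limits predicted by Kenyon, Miller, Sheffield, and Wilson. The proof starts from the recently established convergence of the square-ice height function in the plane, and combines it with a bijection that moves the poles of the orientation.
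\end{abstract}

\section{Introduction}

\subsection{Bipolar orientations}

A \textit{bipolar orientation} of a plane graph with two marked boundary vertices S and N is an acyclic orientation whose only source is S and whose only sink is N. The boundary then consists of two directed paths from S to N, the west and east arcs. The \textit{NW path} of an edge continues from it to N, always taking the west-most outgoing edge. The \textit{SE path} goes back to S along the east-most incoming edges, and the NE and SW paths are defined likewise. The NW paths form a tree, and so do the SE paths. The \textit{peano curve} runs between these two trees and traverses every edge once. Together, the SE and NW paths of an edge $e$ separate the edges that it traverses before $e$ from those that it traverses afterwards.

Kenyon, Miller, Sheffield, and Wilson \cite{KMSW} chose the graph and the orientation together at random. They encoded the two trees by a random walk, and proved convergence in the peanosphere sense to Liouville quantum gravity decorated by $\SLE_{12}$. Because the SLE is independent of the surface, one expects to see the same curve on a fixed Euclidean lattice, and they conjectured this for the square lattice in \cite{KMSW2}. The walk encoding gives no information there. We identify the limit on the square lattice by a different route.

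\subsection{Square ice}\label{sec:ice}

We measure directions counterclockwise from north, in quarter turns. The edges of $\delta\Z^2$ will also be called \textit{sites}. Vertical edges are even, horizontal edges are odd, and two sites are adjacent if they meet at a right angle. A \textit{height function} $h$ assigns to each site an integer of its own parity, so that adjacent heights differ by $1$. Reading $h$ modulo $4$ as a direction orients the edges. For a simply connected piece of the grid, this is a bijection between bipolar orientations and height functions whose boundary values record the direction of the two boundary arcs \cite{KMSW2}. The uniform measure on height functions is \textit{square ice}.

A \textit{framing} of a simple path is a continuous real lift $\tau$ of its direction, with corners rounded off. A primal or dual lattice path has \textit{type} $u\in\Z/4\Z$ if $h-\tau\equiv u$ at each site that it traverses or crosses. In that case $h-\tau$ is constant along the path. Directed paths have type $0$ and their reversals have type $2$. We orient dual edges by turning primal ones to the left, so that directed dual paths have type $-1$ and their reversals have type $1$. All edges on the left of a NW path point into it. Hence each NW path has a \textit{companion} of type $-1$ running along its left side.

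Duminil-Copin, Kozlowski, Lammers, and Manolescu \cite{DKLM} proved that the six-vertex height function in the plane converges to the Gaussian free field (GFF) for weights $\sqrt3\le c\le2$. The preprint \cite{OAI} extends this to $0<c\le2$, which includes square ice ($c=1$), and we take that theorem as an input. Conformal invariance of the height function itself is the subject of \cite{ADHLM}. Section~\ref{sec:local} below has a related aim, but does not use that work.

\subsection{SLE and imaginary geometry}

Our main result, Theorem~\ref{thm:main}, says that the NW paths converge to the flow lines of the limiting field, in the sense of Miller and Sheffield \cite{IG1,IG4}, with $\kappa=4/3$. It follows that the peano curve converges to a space-filling SLE with $\kappa'=12$. The convergence is uniform for the paths. For the peano curve we prove it in $L^p$ but not uniformly; see Section~\ref{sec:open}.

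Convergence of a field says little about its curves. For level lines of the discrete GFF, Schramm and Sheffield \cite{SS} had to identify the boundary values of the field along the rough lattice curve. For the uniform spanning tree, the curves came first \cite{LSW}, and the field can be derived from them \cite{BLR}. For square ice we know neither how to control the field next to a rough winding boundary nor an observable that converges.

Instead we condition on the \textit{continuum} flow line $\eta$ of the limiting field. Exactly when $\kappa=4/3$, the field on either side of $\eta$ has the boundary values that a directed boundary gives in a polygon. We show that the limit of the field determines the law of the lattice configuration in total variation. So away from $\eta$ the orientation looks like the uniform bipolar orientation of a polygon. In a polygon, a bijection lets us prove that NW paths cannot leave the west boundary once they are close to it. Therefore they cannot leave $\eta$ either.

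\subsection{Outline}

Section~\ref{sec:est} collects estimates for square ice and constructs barriers to directed paths. Section~\ref{sec:local} shows that the limiting field determines the local law. Section~\ref{sec:poles} gives the bijection and studies paths near the boundary of a polygon. Section~\ref{sec:limit} states and proves the scaling limit.

\section{Square ice estimates}\label{sec:est}

\subsection{Known results}

We extend $h$ to a piecewise constant function and write $h(\phi)=\int h\phi$. A \textit{circuit} for $h$ is a cycle of diagonally adjacent even sites. A circuit in an annulus is always meant to surround the hole. We use four facts.

\medskip\noindent\textbf{(A) Monotonicity} \cite{DHLRR,She}. Given its boundary values, $h$ is positively associated and stochastically increasing in them. This stays true if the measure is weighted by a product of functions of single heights. If the boundary values are nonnegative, then pinning further even sites to $0$ makes $|h|$ stochastically smaller.

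\medskip\noindent\textbf{(B) Circuits} \cite{DHLRR,DKMO}. Fix an annulus $A$ and an even number $k$. Suppose the boundary values lie in $[-k,k]$ and are imposed at a fixed positive distance from $A$. Then the probability of a circuit in $A$ with $h\ge k+2$ is bounded below as $\delta\to0$. In a fixed square with zero boundary values, so is the probability of a circuit in $A$ with $h=0$.

\medskip\noindent\textbf{(C) Contours} \cite{GL,DKLM}. Call the boundary conditions \textit{flat} if $h=0$ at all even sites outside a finite set. Join two diagonally adjacent odd sites when their two common neighbors have different heights, and call the resulting clusters \textit{contours}. Then
\[h=\sum_C \sigma_C f_C,\]
where $f_C$ is determined by $C$, takes values in $\{0,1,2\}$, vanishes outside $C$, and is constant in each hole of $C$. Given the contours, the $\sigma_C$ are independent fair signs. Given the outermost contours, the heights in their holes are again flat, up to constants. For $r\ge10\delta$, the probability that a contour crosses an annulus with radii $r$ and $R\ge2r$ is at most $\min\{1-c,\,C(r/R)^c\}$.

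\medskip\noindent\textbf{(D) The plane.} As flat domains exhaust the plane, the law of $h$ modulo constants in $4\Z$ converges to a translation-invariant \textit{plane state}. Its gradient is invariant under the lattice symmetries and under $h\mapsto-h$, and is the limit of the balanced torus measures \cite{GL,DKLM}. By \cite{OAI}, for smooth compactly supported $\phi$ of mean zero, $h(\phi)$ converges in law as $\delta\to0$ to a centered Gaussian of variance
\begin{equation}\label{eq:var}
-\frac3{\pi^2}\iint\phi(x)\phi(y)\log|x-y|\,dx\,dy .
\end{equation}
We normalize the GFF in this way throughout.

\subsection{Tight sequences}

Say that a sequence of laws, indexed by $\delta\to0$, is \textit{tight} in an open set $U$ if two conditions hold. First, the heights in any bounded part of $U$ are uniform given the other heights. Second, for compact $K\subset U$ and $\rho>0$, the probability that $K$ contains a path of diameter $\rho$ on which $|h|>k$ tends to $0$ as $k\to\infty$, uniformly in $\delta$.

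Reveal contours one generation at a time, and cover a ball by boundedly many annuli. By (C),
\begin{equation}\label{eq:nest}
\begin{gathered}\text{the greatest number of nested contours of diameter at least $r$}\\ \text{that meet a given ball of radius $2r$ has an exponential tail.}\end{gathered}
\end{equation}
Summing over scales bounds every moment of $h(\phi)$, for bounded compactly supported $\phi$ of mean zero.

A path of diameter $\rho$ contains a site that is enclosed by no contour of diameter less than $\rho/2$. So \eqref{eq:nest} shows that flat boundary conditions in a simply connected domain are tight, and by (A) so are bounded ones. The rate depends only on the bound and on the ratio of $\rho$ to $\operatorname{diam}K+\operatorname{dist}(K,\text{boundary})$. The plane state is tight in a bounded set $U$ once we subtract the multiple of $4$ nearest to an average of $h$ taken outside $U$.

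\begin{lemma}\label{lem:contig}
Any two sequences that are tight in a Jordan domain $U$ are mutually contiguous on compact sets $K\subset U$. That is, if an event on $K$ has probability at least $p$ under one, then for small $\delta$ it has probability at least $p'>0$ under the other. Here $p'$ depends only on $p$, $K$, $U$, and the rates of tightness.
\end{lemma}

\begin{proof}
Choose an annulus $A\subset U$ around $K$, and a thinner annulus $A_1$ in its middle. Reveal the heights off $A$. Then reveal the clusters of $\{|h|>k\}$ attached to $\partial A$, together with their neighbors. Let $\xi$ and $\zeta$ be the data revealed on the outer and inner sides. For large even $k$, with probability close to $1$ the clusters stay near $\partial A$, and we consider only such data. Under either law, the probability of $(\xi,\zeta)$ is a function of $\xi$ times the number $Z(\xi,\zeta)$ of completions. So it suffices to show that $Z(\xi,\zeta)$ is within a constant factor of a product $a(\xi)b(\zeta)$.

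By (A) and (B), a fixed fraction of the completions have circuits with $h\ge k+2$ on both sides of $A_1$. On the outermost and innermost such circuits, $\ell$ and $\ell'$, we have $h=k+2$. Decomposing according to $(\ell,\ell')$, we only need to factor the number $Z(\ell,\ell')$ of height functions between two circuits of equal height, which we take to be $0$.

Fix a circuit $\ell_0$ in the middle of $A_1$. The ratio $Z(\ell,\ell_0)Z(\ell_0,\ell')/Z(\ell,\ell')$ is the probability that $h=0$ on $\ell_0$. By (A) it is at most the probability $q$ of the same event in $A_1$ with flat boundary conditions. By (A) and (B), with probability at least $c$ there are zero circuits in $A_1$ on both sides of $\ell_0$. Conditioning on the extreme ones and using (A), the ratio is at least $cq$.
\end{proof}

\begin{lemma}\label{lem:side}
Suppose that the boundary values in a polygon are bounded, and equal $b$ on an axis-parallel segment centered at $x$. Then $|\E h(z)-b|\le C(|z-x|+\delta)^c$, uniformly in $\delta$.
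\end{lemma}

\begin{proof}
By symmetry take $b=0$ and prove the upper bound. By (A) we may raise the boundary values off the segment so that they lie in $[1,k]$. Explore the interface that bounds the boundary cluster of $\{h\ge1\}$, from one end of the segment to the other. This reveals only the heights $0,1,2$.

Suppose the interface has just reached $B(x,2r)$. Unpin the segment inside this ball, and attach the outer half of the ball to the domain. By (A) this makes zero circuits less likely. The new boundary values are bounded, so by Lemma~\ref{lem:contig} and (B) there is, with probability at least $c$, an arc of zeros that keeps the interface out of $B(x,r)$. Thus the interface reaches $B(x,2|z-x|)$ with probability at most $C(|z-x|+\delta)^c$. If it does, stop it there; the conditional mean of $h(z)$ is bounded, by (A). If it does not, then $z$ is surrounded by zeros and the conditional mean is $0$.
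\end{proof}

\subsection{Barriers}

We need crossing estimates for paths whose direction is tied to the height. A reflection does not preserve the relevant monotone events, so the general theorem of K\"ohler-Schindler and Tassion \cite{KT} does not apply. The next lemma uses only translations and quarter turns. It borrows from \cite{KT} the idea of carrying a small gap up through the scales and closing it at the end.

\begin{lemma}\label{lem:geom}
There is a constant $N$ with the following property. Let $\ell_k=1000^k$. For $0\le k\le n$, let $\nu_k$ be a probability measure on paths in $\Z^2$ that cross $[-\ell_k,\ell_k]\times[0,\ell_k]$ from bottom to top. Then there are at most $N$ sets of paths in $B(0,N\ell_n)$, each a translated and rotated copy of a set of $\nu_k$-measure at least $1/N$ for some $k$, such that every union of one path from each set contains a cycle around $B(0,3\ell_n)$.
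\end{lemma}

\begin{proof}
Call $k$ \textit{closed} if the conclusion holds at scale $k$ with a constant $N_0$, to be fixed below. Scale $0$ is closed, since one of three edges is used with probability at least $1/3$. Let $k_0\le n$ be the largest closed scale, and let $r=3\ell_{k_0}$.

We claim that there is an absolute constant $c$ such that for $k_0\le k\le n$ the following holds. There are lattice points $p,q$ with $\ell_k/10\le|p-q|\le10\ell_k$, and a set $\mathcal H_k$ of $\nu_k$-measure at least $c$, all of whose paths meet both $B(p,r)$ and $B(q,r)$.

This is trivial for $k=k_0$. Assume it for some $k<n$, and put $v=q-p$. Along each of the six horizontal lines at heights $j\ell_{k+1}/7$, $1\le j\le 6$, lay a chain of boundedly many points with steps in $\{\pm v,\pm iv\}$. Each chain stays within $20\ell_k$ of its line, and runs from the left of the rectangle of scale $k+1$ to its right. Consider a path of $\nu_{k+1}$ and one of the chains. Either the path meets the $r$-ball around a point of the chain, or it separates two consecutive balls within the horizontal strip that it crosses. Counting the four possible steps, this gives five kinds of outcome, so two chains have the same kind. Pass to a set $\mathcal A$ of measure at least $c$ on which these two chains and the points involved are fixed.

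If the paths of $\mathcal A$ meet two balls, the claim holds for $k+1$. Otherwise they separate two pairs of balls, which differ by a translation $w$ with $|w|\ge\ell_{k+1}/10$. Any path of $\mathcal A+jw$ and any path of $\mathcal A+(j+1)w$ then separate a common pair. So both of them meet every path of a suitable copy of $\mathcal H_k$. Repeating this gives a connected set along any bounded multiple of $w$. Four such sets, in the directions $w$ and $iw$, contain a cycle around $B(0,3\ell_{k+1})$. All constants here are absolute, so with $N_0$ large, $k+1$ would be closed. This contradiction proves the claim.

If $\ell_n\le100N_0\ell_{k_0}$, cover $B(0,3\ell_n)$ by overlapping $r$-balls, surround each by a cycle from scale $k_0$, and take the outer boundary. Otherwise put such cycles around the points of a large square loop with steps $\pm v,\pm iv$, where now $v=q-p$ at scale $n$. Consecutive cycles are joined by copies of $\mathcal H_n$.
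\end{proof}

A \textit{piece} of size $\rho\in\delta\Z$ is a simple dual path, stopped when the width or height of its bounding box first equals $\rho$. We frame it so that $\tau\in[0,4)$ at its end. A \textit{barrier} around a connected compact set $K$ is a connected union of at most $N$ pieces of the same size $\rho$, which lies within $C\rho$ of $K$ and contains a cycle around $K$. Here $C$ is a large absolute constant, and $N$ is a large constant depending only on $\operatorname{diam}K/\rho$.

\begin{lemma}\label{lem:barrier}
Fix an integer $k$. For tight sequences the following events have probabilities bounded below as $\delta\to0$, as long as they take place in a compact subset of the region of tightness:
\begin{enumerate}
\item for two independent samples $h,h'$, a given annulus contains a cycle of adjacent sites around its hole on which $h-h'\ge k$;
\item for given $K$ and $\rho$, there is a barrier with $h-\tau\le k$ on every piece;
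\item there is such a barrier with $h-\tau\ge k$ on every piece.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin in the plane state. Let $\phi$ be a radial probability density.

For (1), put $d=h-h'$. By planar duality and the symmetry $d\mapsto-d$, a square of any size concentric with $\phi$ is crossed vertically by $\{d\ge d(\phi)-2\}$ with probability at least $1/2$. Let $\nu_j$ be the law of such a crossing at scale $j$, given that one exists.

For (2), start at the face at the center of $\phi$. Use fair coins to choose one of the types $\pm1$ and one of the two rules ``left-most'' and ``right-most''. Follow the resulting dual path until it becomes a piece. Along it, $h-\tau$ equals the last height up to $O(1)$. Reflecting the plane and negating $h$ shows that the last height minus $h(\phi)$ has a symmetric law. Condition on this difference being nonpositive. For each scale $j$ below $\rho/2$, the initial part of the piece contains a crossing of the rectangle of that scale, up to a rotation. Let $\nu_j$ be the law of this crossing, given the most likely rotation. For (3), use the opposite sign.

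Apply Lemma~\ref{lem:geom}. Translating $\phi$ by a bounded amount changes $h(\phi)$ by a tight amount. So each of the resulting sets has probability bounded below of containing a path with $d\ge d(\phi)-C$ in case (1), or a path that extends to a piece with $h-\tau\le h(\phi)+C$ in case (2). By Lemma~\ref{lem:contig} the same holds in a large flat square. There $h(\phi)$ is tight, so we may drop it after increasing $C$. The events are now monotone, and by (A) they occur together with probability bounded below. This gives a cycle around a small ball. Adding a constant to the boundary values changes $C$ to any desired level. Finally, cover $K$, or the core curve of the annulus, by small balls, and use (A) and Lemma~\ref{lem:contig} again.
\end{proof}

Lemma~\ref{lem:contig} gives these bounds in a Jordan domain. For a positively associated law they hold in any open set, since we can combine small balls directly.

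\section{The limiting field and the local law}\label{sec:local}

\subsection{Screening}

The next result says that the microscopic configuration in one region feels the configuration elsewhere only through macroscopic averages. We observe the heights through Gaussian noise, as in stochastic localization \cite{Eld}, because this preserves positive association. We then use cluster swapping \cite{She}.

\begin{prop}\label{prop:screen}
Let $K$ be a compact subset of a bounded Jordan domain $V$, let $F_\delta$ be events determined by the heights in $K$, and let $\eps>0$. Consider finitely many sequences that are tight near $\overline V$. Then there are finitely many squares in $V$, and $[0,1]$-valued functions $\Phi_\delta$ of the averages of $h$ over these squares, Lipschitz uniformly in $\delta$, such that for each sequence
\[\limsup_{\delta\to0}\E\,\big|\E[\mathbf 1_{F_\delta}-\Phi_\delta\mid h|_{V^c}]\big|\le\eps .\]
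Moreover, for $f\in C_c^\infty(V)$, the conditional law of $h(\Delta f)$ given $h|_{V^c}$ converges in probability to the Gaussian law in \textup{(D)}.
\end{prop}

\begin{proof}
We first work in a flat square whose side grows very fast as $\delta\to0$. Reveal contours from the outside until we reach a hole that is much smaller than the square but much larger than $V$. The height of this hole is a sum of many independent signs, and the heights inside it are flat. So near $V$, up to $o(1)$ in total variation, $h$ is a sample of the plane state plus an independent multiple of $4$ whose law is nearly invariant under adding $4$. We view everything modulo this shift.

The limit of $h$ modulo $4$ is the GFF plus an independent uniform constant. To see this, let $\int\phi$ be a nonzero multiple of $\pi/2$. By (D), distant translates of $e^{ih(\phi)}$ are nearly orthogonal. They all have the same mean, so averaging them shows that this mean tends to $0$.

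Choose an annulus $A\subset V$ around $K$, made of squares, leaving a collar on each side of it within $V\setminus K$. Let $\Pi$ be the projection of $L^2(A)$ onto the functions that are constant on the squares of a grid of mesh $\rho$. With $W$ an independent white noise on $A$ and $m\ge1$, put
\[Y=mh+W,\qquad Y'=m\Pi h+W .\]

\textit{The noise hides the fine structure.} Write $h=g+f$, where $f$ is the contribution of the contours of diameter less than $r$ that meet or enclose a point of $A$. Condition on $g$ and on the contours. Let $M$ be the Gram matrix in $L^2(A)$ of the functions $f_C$ that occur in $f$, and let $f'$ be $f$ with resampled signs. Comparing signs with Gaussians, the chi-square distance from the law of $Y$ to that of $mg+W$ is
\[\E\,e^{m^2\langle f,f'\rangle}-1\le\det(1-m^4M^2)^{-1/2}-1\]
whenever $m^2\|M\|<1$. By \eqref{eq:nest},
\[\E\operatorname{Tr}M^2=\E\iint_{A\times A}\Big(\sum_Cf_C(x)f_C(y)\Big)^2\le C\iint_{x\in A,\ |x-y|\le r}\Big(1+\log\frac r{|x-y|}\Big)^2\le Cr^2 .\]
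So for small $r$, $Y$ is close to $mg+W$ in total variation, and likewise $Y'$ is close to $m\Pi g+W$.

By (C) and \eqref{eq:nest}, $\limsup_\delta\E\|g-\Pi g\|^2\to0$ as $\rho\to0$, because a small square is rarely met by a contour of diameter $r$. Hence, for given $m$, we can choose $r$ and then $\rho$ so that $(g,Y)$ and $(g,Y')$ are as close in total variation as we like. Note that $g=h$ at distance more than $r$ from $A$, and that $f(\phi)$ is small in $L^4$ for bounded $\phi$.

\textit{The covariance across $A$ is small.} Let $\phi_1$ and $\phi_2$ be probability densities supported in small discs, one in each collar. Let $G_i$ be $h(\phi_i)$ minus the average of $h$ over $A$. That average has mean conditional variance $O(m^{-2})$ given $Y$. So
\[\E\Cov(h(\phi_1),h(\phi_2)\mid Y)=\E\Cov(G_1,G_2\mid Y)+O(1/m).\]
The $G_i$ have bounded fourth moments, so by the previous step we may replace $Y$ by $Y'$ on the right. Now $Y'$ is a noisy observation of finitely many averages, so the result converges as $\delta\to0$ to its value for the GFF. This value tends to $0$ as $m\to\infty$ and $\rho\to0$, by the Markov property of the GFF. Thus
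\begin{equation}\label{eq:cov}
\lim_{m\to\infty}\limsup_{\delta\to0}\E\Cov(h(\phi_1),h(\phi_2)\mid Y)=0 .
\end{equation}

\textit{Swapping.} Given $Y$, let $h$ and $h'$ be independent samples, and put $d=h-h'$. The sign of $d$ is constant on each cluster $\mathcal C$ of $\{d\ne0\}$, and exchanging $h$ with $h'$ on $\mathcal C$ preserves the law. Therefore
\begin{equation}\label{eq:swap}
2\Cov(h(\phi_1),h(\phi_2)\mid Y)=\E\Big[\sum_{\mathcal C}d(\phi_1\mathbf 1_{\mathcal C})\,d(\phi_2\mathbf 1_{\mathcal C})\,\Big|\,Y\Big],
\end{equation}
and every term is nonnegative. Let $X$ be the event that a cluster of $\{d\ge2\}$ joins $K$ to $V^c$.

Surround the support of $\phi_i$ by a small annulus in its collar. Let $M_i$ be the sum of $d(\phi_i\mathbf 1_{\mathcal C})$ over the positive clusters that contain a cycle in this annulus. Condition on the outermost such cycle. Inside it, $d$ has mean at least $2$ by (A), and the clusters that do not touch it contribute mean zero. So $\E[M_i\mid Y]$ is at least twice the conditional probability that the cycle exists. Let $X_i$ be the event that $\{d\ge2\}$ contains a cycle that goes around the $i$th collar and crosses the small annulus.

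On $X\cap X_1\cap X_2$, all these cycles lie in one cluster. All five variables are increasing in $(h,-h')$, so by (A) the right side of \eqref{eq:swap} is at least
\[\P(X\mid Y)\prod_{i=1,2}\P(X_i\mid Y)\,\E[M_i\mid Y].\]
Subtract from $h$ the multiple of $4$ nearest to the average of $Y/m$. The result is tight in the collars, uniformly in $m$. By Markov's inequality, so is its conditional law given $Y$, except on an event of arbitrarily small probability. Off that event, Lemma~\ref{lem:barrier}(1) bounds the product below, uniformly in $m$. By \eqref{eq:cov}, $\limsup_\delta\P(X)\to0$ as $m\to\infty$.

When no cluster joins $K$ to $V^c$, swapping the clusters that meet $K$ replaces $h|_K$ by $h'|_K$ and leaves $h|_{V^c}$ unchanged. So $h|_K$ and $h|_{V^c}$ are nearly conditionally independent given $Y$, in total variation. By the first step, the same is true given $Y'$.

\textit{Conclusion.} Let $Q(Y',\cdot)$ be the conditional law of $h|_K$ given $Y'$, chosen to commute with adding $4$. We have shown that the distance between the conditional law of $h|_K$ given $h|_{V^c}$ and $\E[Q(Y',\cdot)\mid h|_{V^c}]$ can be made arbitrarily small in mean. This distance depends only on the gradient of $h$ near $\overline V$. By Lemma~\ref{lem:contig} it can therefore be made small for the given tight sequences as well. Take $\Phi_\delta=\E[Q(Y',F_\delta)\mid h]$. This is a Gaussian convolution in the averages, so it is uniformly Lipschitz.

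For the last assertion, let $K$ contain the support of $f$. For the GFF, $h(\Delta f)$ is independent of the field on $A$. So the law of $h(\Delta f)$ under $Q(Y',\cdot)$ converges in probability to the stated Gaussian law.
\end{proof}

\begin{corollary}\label{cor:transfer}
\textup{(a)} Every subsequential limit of a tight sequence has the Markov property of the GFF. In a disc, it is the sum of a harmonic function determined by the field outside and a zero-boundary GFF. The latter is independent of all limits of functions of the heights outside the disc.

\textup{(b)} Suppose that two sequences are tight near $\overline V$, with limiting laws $\mu$ and $\nu$ on $V$, and that under them the probabilities of $F_\delta$ tend to $p$ and $q$. Then for each $\eps>0$ there is a $[0,1]$-valued function $\Phi$ with $|\int\Phi\,d\mu-p|\le\eps$ and $|\int\Phi\,d\nu-q|\le\eps$.
\end{corollary}

\begin{proof}
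Part (a) is the last assertion of the proposition. For (b), let $\Phi$ be a subsequential limit of $\Phi_\delta$.
\end{proof}

By (b), any quantitative absolute continuity between $\mu$ and $\nu$ passes to the lattice configurations in $K$, whatever the rates of tightness. We may also condition first on an event outside $V$ whose probability is bounded below, since this preserves tightness.

\subsection{Polygons}

A \textit{polygon} is a Jordan domain bounded by finitely many horizontal and vertical segments. We approximate it by moving its sides to the nearest grid lines.

\begin{theorem}\label{thm:field}
In a polygon $\Omega$ with fixed piecewise constant boundary values $b$, the height function converges in law to the GFF with boundary values $b$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:screen}, a subsequential limit has the form $\Gamma+H$, where $\Gamma$ is a zero-boundary GFF and $H$ is a random harmonic function. Let $\phi_\rho$ be a smooth average of the harmonic measures from $z$ of level curves of the Green's function, tending to $\partial\Omega$ as $\rho\to0$. Then $(\Gamma+H)(\phi_\rho)\to H(z)$.

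Let $h^0$ have flat boundary conditions. By (C) and \eqref{eq:nest}, $\E[h^0(x)h^0(y)]$ is at most $C(1+|\log|x-y||)$. It tends to $0$ as $x$ approaches the boundary away from $y$, because a contour enclosing both points must pass between $x$ and the boundary. So $h^0(\phi_\rho)\to0$ in $L^2$ as $\delta\to0$ and then $\rho\to0$.

In general, (A) places $h$ between two flat fields shifted by constants, so $H$ is bounded. Consider a boundary segment on which, without loss of generality, $b=0$. Let $h^+$ have bounded nonnegative boundary values that dominate $b$ and vanish on this segment. Couple so that $h^+\ge h$ and $h^+\ge h^0$. Then
\[h(\phi_\rho)\le h^0(\phi_\rho)+(h^+-h^0)(\phi_\rho).\]
By Lemma~\ref{lem:side}, $\E\max\{H(z),0\}$ is at most a constant times the harmonic measure of the complement of the segment. The same holds for $-H$. Hence $H$ has boundary values $b$ almost everywhere.
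\end{proof}

\section{Moving the poles}\label{sec:poles}

\subsection{The bijection}

Let $e$ be a boundary edge of a polygon $\Omega$, away from the corners. Consider the bipolar orientations whose poles are the two ends of $e$, with all other boundary edges pointing clockwise. Let $\mu_e$ be the uniform measure on them, and call $e$ the \textit{root}. The boundary heights are the direction of the clockwise tangent, with a jump of $4$ at $e$.

Let $e'$ be a second such boundary edge. Let $\Past$ be the set of edges that precede $e'$ on some directed path, and let $\Fut$ be the set of edges that follow it on one. Let $\Rest$ consist of all other edges, including $e$ and $e'$. It is classical that the number of bipolar orientations does not depend on the root \cite{FOR}. We need to know what the change of root does to the heights.

\begin{prop}\label{prop:root}
If $h$ has law $\mu_e$, then $h'=h-4\cdot\mathbf 1_{\Past}-2\cdot\mathbf 1_{\Rest}$ has law $\mu_{e'}$. Consequently, if $\omega(z)$ is the harmonic measure of the clockwise arc from $e'$ to $e$, then every weak limit $q(z)$ of $\P(z\notin\Past)$ satisfies
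\begin{equation}\label{eq:harm}
\omega(z)\le q(z)\le2\omega(z).
\end{equation}
Near a non-corner point $x$ inside the other arc, $\P(z\notin\Past)\le C(|z-x|+\delta)^c$.
\end{prop}

\begin{proof}
The map reverses the edges of $\Rest$. At a vertex of $\Past$, all incoming edges belong to $\Past$. By planarity, the outgoing edges that belong to $\Past$ are the left-most ones, and there is at least one of them except at the tail of $e'$. So whenever a site of $\Past$ is adjacent to a site of $\Rest$, it is the higher by $1$. In the same way, a site of $\Fut$ is lower by $1$ than an adjacent site of $\Rest$. Sites of $\Past$ and $\Fut$ are never adjacent. Thus $h'$ is a height function, and it has the boundary values of $\mu_{e'}$.

In the new orientation, $\Past$ and $\Fut$ are the edges that follow and precede $e$, respectively. So the map is injective. Exchanging the roles of $e$ and $e'$ shows that it is a bijection.

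Taking expectations gives $\E h(z)-\E h'(z)=4\P(z\in\Past)+2\P(z\in\Rest)$, and therefore
\[2\,\P(z\notin\Past)\le4-\E h(z)+\E h'(z)\le4\,\P(z\notin\Past).\]
Now apply Theorem~\ref{thm:field} and Lemma~\ref{lem:side}.
\end{proof}

For the rest of this section we work under $\mu_e$. A simple path that starts on the boundary, where the height is $b$, is framed so that its initial direction lies in $[b-2,b]$. Call a simple dual path \textit{admissible} if it enters $\Omega$ across $e'$ or a later edge of the clockwise arc, and $h\le\tau+1$ at each site that it crosses. An admissible path remains admissible when $h$ is lowered.

\begin{lemma}\label{lem:adm}
An edge $z\ne e$ is crossed by an admissible path if and only if $z\notin\Past$.
\end{lemma}

\begin{proof}
Any two edges of a plane bipolar orientation lie on a common directed path or on a common directed dual path \cite{FOR}. So if $z\in\Rest$, a directed dual path leads from $z$ to $e'$. If $z\in\Fut$, a directed dual path from $z$ stays in $\Fut$ until it leaves $\Omega$. In both cases the reversed dual path has $h=\tau+1$, so it is admissible.

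If $z\in\Past$, there is a reversed directed path $Q$ from the tail of $e'$ to $z$, and $h=\tau_Q+2$ along it. Suppose an admissible path $P$ meets $Q$. Cut both paths at the first such point along $P$. Together with a boundary arc they enclose a triangle, whose angle at that point is one or three quarter turns. By the theorem of turning tangents, $\tau_Q-\tau_P\in\{1,3\}$ there. So $h\ge\tau_P+3$, a contradiction.
\end{proof}

\subsection{The effect of a barrier}

Let $\psi$ map $\Omega$ conformally onto $\{\re>0\}$, sending the root to $\infty$. We describe subsets of $\Omega$ by their images, and take $e'$ at or very near $10i$. By Theorem~\ref{thm:field}, the limiting field has mean $-\frac2\pi\arg\psi'$. From now on, constants do not depend on $\Omega$ or $\psi$ unless we say so.

Let $K$ be a small disc, or an arc of fixed shape, of bounded hyperbolic diameter. We use barriers around $K$ whose pieces have size a small constant times $\operatorname{dist}(K,\partial\Omega)$. By Koebe's theorem the number of pieces is bounded, and there is a multiple $k_0$ of $4$ within $O(1)$ of $-\frac2\pi\arg\psi'$ near $K$. A \textit{tether} is a horizontal segment from the imaginary axis to $K$. In $\Omega$, its framing near $K$ is $k_0+O(1)$.

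\begin{lemma}\label{lem:effect}
There is a constant $k_1$ with the following property. Call a barrier \textup{low} if $h-\tau\le k_0-k_1$ on its pieces, and \textup{high} if $h-\tau\ge k_0+k_1$. Suppose that an admissible path reaches $K$ while avoiding some tether. Then there is no high barrier around $K$. If there is a low one, then no edge of $\Past$ meets $K$.
\end{lemma}

\begin{proof}
Suppose a simple path from the boundary first meets a piece $\gamma$ at its endpoint. Its \textit{offset} is its framing at that point minus the framing of $\gamma$. Write $W(\sigma,x)$ for the winding of a path $\sigma$ around a point $x$. The total turning of a simple arc is the sum of its windings around its two endpoints.

Fix a barrier and one of its pieces $\gamma$. Since the barrier is connected, there is a simple path $\beta$ that follows the tether, then boundedly many subarcs $\sigma$ of other pieces, and stops on first meeting $\gamma$. We claim that its offset is $k_0+O(1)$.

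Continue $\beta$ along $\gamma$ to the final point $x$ of $\gamma$. Compute the turning of this arc, starting from a point of the tether somewhat before the barrier. The winding around that starting point is bounded, so we only need to bound the winding around $x$. The remaining part of the tether contributes $O(1)$. So does $\gamma$, since $x$ lies on the boundary of its bounding box. Let $x'$ be a point of $\gamma$ on the opposite side of that box. Each $\sigma$ has width and height at most the size of $\gamma$, so one of $W(\sigma,x)$ and $W(\sigma,x')$ is at most half a turn. As $\sigma$ avoids $\gamma$, these two windings differ by the difference between the windings of $\gamma[x',x]$ around the two ends of $\sigma$. Those are bounded, because $\gamma[x',x]$ is a simple crossing of its box. This proves the claim.

Now let $P$ be any simple path from the boundary that avoids the tether and first meets the barrier on $\gamma$. It is disjoint from $\beta$. Apply the theorem of turning tangents to the Jordan curve formed by $P$, $\beta$, an arc of $\gamma$, and a boundary arc. This shows that $P$ also has offset $k_0+O(1)$.

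The same holds for any path $Q$ from the boundary to the barrier that is disjoint from $P$. Indeed, the region between the boundary and the barrier is an annulus. In it, $Q$ and the tether both avoid $P$. So $Q$ differs by at most two turns from a path that has the same endpoint and avoids the tether, and each turn changes the offset by $4$.

Take $P$ to be the admissible path. Where it meets the barrier, $h\le\tau_\gamma+k_0+O(1)$, so the barrier is not high. If an edge of $\Past$ meets $K$, let $Q$ be a reversed directed path from $e'$ to that edge. By Lemma~\ref{lem:adm} it is disjoint from $P$. Where $Q$ meets the barrier, $h=\tau_Q+2=\tau_\gamma+k_0+O(1)$, so the barrier is not low.
\end{proof}

Near $K$, the limiting field minus $k_0$ is equivalent in law to the limit in a flat square, uniformly in $\Omega$, on each of the small balls that cover $K$. By Lemma~\ref{lem:barrier}, Corollary~\ref{cor:transfer}, and (A), low and high barriers therefore have limiting probability at least some $c>0$ that does not depend on $\Omega$. When $K$ is a disc, the same holds conditionally on the heights outside a larger disc, provided that the harmonic part of the limiting field is within $k_2$ of $k_0$ near $K$. The constant then depends on $k_2$.

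\subsection{Paths near the boundary}

A \textit{tent} of size $t$ is a square $[0,t]\times[y,y+t]$ contained in $[0,1]\times[-3,3]$.

\begin{lemma}\label{lem:tent}
The probability that an admissible path meets a given tent of size $t$ is at most $Ct+o(1)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Enlarge the tent slightly, so that its corners on the axis are not corners of $\Omega$. Cover its three inner sides by small discs $K_i$. The radius of $K_i$ is proportional to its distance $t_i$ from the axis, and $\sum t_i\le Ct$. Let $A_i$ be the decreasing event that some admissible path first meets the tent in $K_i$. Such a path avoids a tether that runs inside the tent. By (A) and Lemma~\ref{lem:effect},
\[\P(A_i)\,\P(\text{low barrier around }K_i)\le\P(\Past\text{ misses }K_i).\]
For fixed $i$, \eqref{eq:harm} now gives $\limsup_\delta\P(A_i)\le Ct_i$.

It remains to control the discs close to the two corners of the tent, uniformly in $\delta$. There the boundary of $\Omega$ is straight and the boundary values are bounded. So Lemma~\ref{lem:barrier} bounds the probability of a low barrier from below at every Euclidean scale $r\ge C\delta$, with constants that may depend on $\Omega$. The last estimate of Proposition~\ref{prop:root} then gives $\P(A_i)\le C_\Omega r^c$ for the discs at scale $r$. The same estimate applies directly to the boundedly many edges within $C\delta$ of the corner. So the tail of the sum over $i$ is small, uniformly as $\delta\to0$.
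\end{proof}

Thus admissible paths meet only boundedly many tents of each size, on average. We now show that in the limit they do not touch the boundary at all. Let $D_j=[0,2^{-j}]\times[-2,2]$, and let $R_j$ be the event that an admissible path meets $D_j$.

\begin{prop}\label{prop:touch}
We have $\lim_{J\to\infty}\sup_{\Omega,\psi}\limsup_{\delta\to0}\P(R_J)=0$.
\end{prop}

\begin{proof}
Fix $\eps>0$ and a large $J$. Pass to a subsequence along which the field and the finitely many events below converge jointly, and let $p_j=\lim\P(R_j)$. Divide each $D_j$ into tents of size $2^{-j}$, which we call generation $j$. Let $\mathcal T$ be the set of tents of generation at most $J$ that are met by admissible paths. It contains the parent of each of its members, and $\E|\mathcal T|\le CJ$ by Lemma~\ref{lem:tent}.

For a tent $T$, let $b(T)$ be the least $j$ such that $T$ is met by an admissible path stopped on hitting $D_j$. Given $L\ge4$, let $\mathcal H_j$ be the set of tents of generation $j-L$ with $b(T)\le j-3$. Call $j$ \textit{late} if some tent of generation $j-L$ has $j-3<b(T)\le j$. Each tent of $\mathcal T$ is responsible for at most three late pairs $(j,L)$. So we can choose $L\le L_0(\eps)$ such that the expected number of late $j\in[J/2,J]$ is at most $\eps J$. For $k=k(\eps)$ large, the expected number of $j$ with $|\mathcal H_j|>k$ is also at most $\eps J$.

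For a tent $T$ of generation $j-L$, cover $T\cap\{\re=2^{-j}\}$ by $O(2^L)$ small discs. Around each of them take a larger disc, as at the end of the previous subsection. Let $\xi_T$ be the largest deviation, near any of the small discs, of the corresponding harmonic part from the mean of the field. Each $\xi_T$ has bounded mean. By the Poincar\'e and Hardy inequalities, the sum of $\xi_T$ over any $n$ tents is a $C_L\sqrt n$-Lipschitz function of the GFF in the Dirichlet norm. There are at most $C^n$ sets of $n$ tents that are closed under taking parents. Gaussian concentration and a union bound therefore give
\[\E\sum_{T\in\mathcal T}\xi_T\le C_L(1+\E|\mathcal T|).\]
Call $j$ \textit{rough} if $\xi_T>k_2$ for some $T\in\mathcal H_j$. For $k_2=k_2(\eps)$ large, the expected number of rough $j$ is at most $\eps J$.

Now condition on the heights outside $D_{j-2}$. These determine $R_{j-3}$ and $\mathcal H_j$. Suppose that $|\mathcal H_j|\le k$, that $\mathcal H_j$ contains neither of the two end tents of its generation, and that $j$ has conditional probability at most $1/2$ of being late and at most $1/2$ of being rough. Then each small disc belonging to a tent of $\mathcal H_j$ has a high barrier with conditional probability bounded below. These events are increasing. Given $\mathcal H_j$, so is the event that $j$ is not late. By (A) they all occur with conditional probability at least $c(\eps)>0$.

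When they do, $R_j$ fails. For an admissible path would first hit $D_j$ inside a tent of $\mathcal H_j$, hence in one of the small discs, and it would have avoided a tether inside $D_j$. This contradicts Lemma~\ref{lem:effect}. Therefore
\[p_{j-3}-p_j\ge c(\eps)\Big(p_J-2\P(j\text{ late})-2\P(j\text{ rough})-\P(|\mathcal H_j|>k)-C2^{L-j}\Big).\]
Sum over $J/2\le j\le J$. The left sides add up to at most $3$, so $p_J\le C\eps+C(\eps)/J$.
\end{proof}

\begin{theorem}\label{thm:escape}
Fix $t\in(0,1)$. Let $E_J$ be the event that a path of type $-1$ crosses $[2^{-J},t]\times[-1,1]$ from left to right. Then
\[\lim_{J\to\infty}\sup_{\Omega,\psi}\limsup_{\delta\to0}\mu_e(E_J)=0 .\]
\end{theorem}

\begin{proof}
Frame the crossing by attaching its starting point to the axis with a horizontal segment. The constant $h-\tau$ is congruent to $-1$ modulo $4$, so it is at most $-1$ or at least $3$. Reflecting in a horizontal line and negating $h$ sends $\tau$ to $-2-\tau$. This exchanges the two cases, and maps $\mu_e$ to the corresponding measure in the reflected polygon. So it suffices to bound the decreasing event $E'_J$ that some dual path $\gamma$ with $h\le\tau-1$ makes the crossing.

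By \eqref{eq:harm} and Lemma~\ref{lem:adm}, an admissible path enters $[0,t]\times[-2,2]$ with limiting probability at least $ct$. By Lemma~\ref{lem:tent} there is $\theta=\theta(t)>0$ such that, with probability at least $ct/2$, one first enters through the part $K$ of the boundary of this rectangle where $\re\ge\theta$. By (A), this event, a low barrier around $K$, and $E'_J$ occur together with probability at least $c(t)\P(E'_J)$.

In that case the last edge crossed by $\gamma$ is not in $\Past$, by Lemma~\ref{lem:effect}. So some admissible path $P$ meets $\gamma$. If $P$ meets $D_J$ first, then $R_J$ occurs. Otherwise follow $P$ until it first meets $\gamma$, then follow $\gamma$ backwards, and then the horizontal segment. This is a simple crosscut that ends below its starting point, so its final direction is $-3$ in the half-plane. Its framing along $\gamma$ is therefore $\tau_\gamma-2$. So it is admissible until it reaches $D_J$, and again $R_J$ occurs. Now apply Proposition~\ref{prop:touch}.
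\end{proof}

\section{Scaling limit}\label{sec:limit}

\subsection{Statement}

Let $D$ be a polygon, and let S and N be distinct boundary points that are not corners. Let $\mathbf h$ be the GFF in $D$ whose boundary values are the direction of the two arcs from S to N. By \eqref{eq:var}, $\frac\pi{\sqrt3}\mathbf h$ has the normalization used in imaginary geometry. Its flow lines are taken with $\chi=2/\sqrt3$, that is, $\kappa=4/3$. One unit of $\mathbf h$ is then a quarter turn, as it is on the lattice.

\begin{theorem}\label{thm:main}
Choose a bipolar orientation of the grid $\delta\Z^2$ in $D$, with poles at S and N, uniformly at random. As $\delta\to0$, the following converge jointly in law.
\begin{enumerate}
\item The height function converges to $\mathbf h$.
\item For any finite set of points of $D$, the NW, SW, NE, and SE paths of the nearest edges converge, uniformly up to reparametrization, to the flow lines of $\mathbf h$ with angles $\frac\pi4,\frac{3\pi}4,-\frac\pi4,-\frac{3\pi}4$. After hitting the boundary, each flow line is continued along it to the appropriate pole.
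\item The peano curve, parametrized by the fraction of edges traversed, converges in $L^p([0,1])$ for every $p<\infty$ to the space-filling curve between the NW and SE flow lines, parametrized by fraction of area. This curve is an $\SLE_{12}(0;2)$ from S to N.
\end{enumerate}
\end{theorem}

\subsection{Imaginary geometry background}

We use the following facts from \cite{IG1,IG4}. Write $\eta_w$ and $\eta^*_w$ for the flow lines from $w$ with angles $\frac\pi4$ and $-\frac{3\pi}4$, stopped on the boundary. They are simple curves and local sets, and are determined by $\mathbf h$. With our boundary values, $\eta_w$ ends on the open west arc and $\eta_w^*$ on the open east arc.

Flow lines of the same angle merge when they meet. The flow lines from rational points form two trees, and branch points are dense on every branch. A continuous space-filling curve runs between the trees, and $\eta_w\cup\eta_w^*$ separates the points that it visits before $w$ from those that it visits afterwards. Its law is read off from the boundary values, and here it is $\SLE_{12}(0;2)$. A fixed point $z$ is almost surely visited only once. It lies on no flow line from another rational point, and any $\eta_w$ that passes close to $z$ merges with $\eta_z$ close to $z$.

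Given one of these flow lines, the field in the slit domain $\Omega$ is a GFF. If $\psi$ maps $\Omega$ onto $\{\re>0\}$, then the conditional mean plus $\frac2\pi\arg\psi'$ has piecewise constant boundary values $u$. For a flow line with direction $\tau$ and an angle of $\theta$ quarter turns, the heights on its right and left sides are $\tau-\theta\pm\frac{2\lambda'}{\pi\chi}$, where $\lambda'=\pi\sqrt\kappa/4$. For $\kappa=4/3$ this fraction is $\frac12$. So the values of $u$ are integers, which modulo $4$ are as follows:
\[
\begin{array}{c|cccc}
&\text{right of }\eta_w&\text{left of }\eta_w&\text{right of }\eta_w^*&\text{left of }\eta_w^*\\\hline
u&0&1&2&3
\end{array}
\]
On the west arc of $D$ we have $u=0$.

\subsection{Proof of the theorem}

Part (1) is Theorem~\ref{thm:field}. For the rest, start from any sequence $\delta\to0$. Pass to a subsequence and a coupling in which the field, and the indicators of the countably many crossing events used below, converge almost surely.

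\begin{lemma}\label{lem:stick}
Almost surely the following holds for every rational $w$. Suppose that arcs of NW paths converge in the Hausdorff sense to a set $X\subset D$. If their initial points converge to a point of $\eta_w$ and $w\notin X$, then $X\subset\eta_w$. If their final points converge to a point of $\eta_w^*$ and $w\notin X$, then $X\subset\eta_w^*$. Moreover, no arc of a NW path starts within $o(1)$ of a compact part of the open west arc and moves a macroscopic distance away from that arc while staying near this part.
\end{lemma}

\begin{proof}
Let $\Omega$ be the slit domain, and consider a compact part of a boundary arc with value $u$. We show that in the limit no path of type $u-1$ leaves it. More precisely, normalize $\psi$ so that this part becomes $[-i,i]$. We show that for each small $t$, the limiting probability that such a path crosses $[2^{-J},t]\times[-1,1]$ from left to right tends to $0$ as $J\to\infty$.

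Translating by $\delta(1+i)/2$ and adding $1$ to the heights preserves square ice, and raises both the type and $u$ by $1$. So we may assume $u=0$.

Let $\nu$ be the law of the GFF in $\Omega$ with mean $-\frac2\pi\arg\psi'$. The conditional mean of $\mathbf h$ differs from this by a harmonic function that vanishes on the arc. By the Cameron--Martin theorem, on a neighborhood of $[0,t]\times[-1,1]$ the conditional law of $\mathbf h$ is absolutely continuous with respect to $\nu$. The density does not depend on $J$.

Fix $J$ and a Jordan domain $V$, compactly contained in this neighborhood, that contains $[2^{-J},t]\times[-1,1]$. Approximate $(\Omega,\psi)$ in the Carath\'eodory sense by rooted polygons. By Theorem~\ref{thm:field}, the limits of their measures $\mu_e$ approach $\nu$ in total variation on $V$. For these measures, Theorem~\ref{thm:escape}, applied to a slightly shorter and wider rectangle, bounds the crossing probability by a quantity that tends to $0$ with $J$ and does not depend on the polygon.

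Corollary~\ref{cor:transfer}(b) carries this bound over to our orientation, conditioned on the flow line, at the cost of the fixed density. To justify the conditioning, partition the possible flow lines into events on which $V$ can be taken fixed, and on which $\psi|_V$ and the conditional law on $V$ are nearly constant. Each such event is determined by $\mathbf h$ outside $\overline V$. So it can be approximated by lattice events outside $V$, on which we may condition. Dominated convergence gives the claim.

By the table, the excluded types on the two sides of $\eta_w$ are $-1$ and $0$. These are the types of the companion of a NW path and of the path itself. On the two sides of $\eta^*_w$ the excluded types are $1$ and $2$, which are those of the two reversals. If an arc of a NW path, or its reversal, started near the flow line and left it away from its ends, then its last departure would give one of the excluded crossings for every $J$. The west arc is treated in the same way, with $\Omega=D$.
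\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first strengthen Lemma~\ref{lem:stick}. Suppose the initial points converge to $x\in\eta_w\setminus\{w\}$. We claim that $X$ lies in the part of $\eta_w$ from $x$ onwards. If not, stop the arcs before they come near $w$. By the lemma, their limit lies in $\eta_w$ and contains an arc of $\eta_w$ before $x$. Some $\eta_{w'}$ with $w'\notin\eta_w$ merges into the interior of this arc. Then $x\in\eta_{w'}$, but the limit is not contained in $\eta_{w'}$, contrary to the lemma. In the same way, if the final points converge to $x\in\eta_w^*\setminus\{w\}$, then $X$ lies in the part of $\eta_w^*$ from $x$ onwards.

Now follow the NW path from $z$ until it leaves a small ball around $z$, and let $X$ be a Hausdorff limit. We claim that $X$ meets some $\eta_w$ or $\eta_w^*$ at a point other than $w$. Otherwise, take two points of $X$. Every rational $w$ visited between them would belong to $X$, since $\eta_w\cup\eta_w^*$ separates them. Then $X$ would contain an open set, which is absurd.

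The set $X$ cannot meet $\eta_w^*\setminus\{w\}$, because by the first paragraph $z$ would then lie on it. So $X$ meets some $\eta_w\setminus\{w\}$ close to $z$. By the first paragraph, applied to every subarc, the path from then on follows $\eta_w$ without backtracking until it comes near the boundary. Also $\eta_w$ merges with $\eta_z$ close to $z$. Shrinking the ball, we see that an initial part of the NW path converges uniformly to $\eta_z$.

Let $x$ be the endpoint of $\eta_z$ on the west arc. Our boundary values dominate those of $\mu_e$ with the root $e$ next to S, and agree with them on the west arc. The existence of admissible paths is a decreasing event, so Proposition~\ref{prop:touch} applies to our orientation. Hence, for each point $s$ of a countable dense set beyond $x$ on the west arc, all edges close enough to $x$ lead to $s$ by directed paths. By the reflected statement, they are also reachable from each such point before $x$. So a NW path that passes close to a point of the open west arc joins the arc close to that point.

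It follows that our path joins the west arc within $o(1)$ of $x$, and that before doing so it approaches no other point of the open arc. By the last assertion of Lemma~\ref{lem:stick}, it cannot move away from the arc either. After joining, it follows the arc to N. This proves (2) for NW paths. The other three cases follow by reflecting the polygon and reversing the orientation. All the limits are functions of $\mathbf h$, so the convergence is joint.

For (3), the order in which the peano curve traverses the edges nearest to $z$ and $w$ is determined by the side of the SE and NW paths of $z$ on which $w$ lies. By (2), this order converges in probability to the continuum order. So the time $t_\delta(z)$ at which the peano curve reaches $z$ converges in probability to the time at which the continuum curve $\eta'$ does. The $p$th power of the $L^p$ distance between the two curves is, up to $o(1)$, the average over $z$ of $|z-\eta'(t_\delta(z))|^p$. Since $\eta'$ is continuous, this tends to $0$ in probability.
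\end{proof}

\begin{remark}
Two facts single out square ice. Proposition~\ref{prop:root} needs all configurations to have equal weight. The table of boundary values needs the height gap across a flow line to be exactly one lattice unit. The latter is the winding gap of $\pi/2$ that was used in \cite[Section~5]{KMSW} to explain heuristically why $\kappa'=12$.
\end{remark}

\section{Open question}\label{sec:open}

We have not shown that the peano curve converges uniformly. Two NW paths that converge to the same flow line might run side by side for a macroscopic distance before they merge. The peano curve would then make a long excursion of vanishing area between them. We expect that this does not happen, and it would be interesting to prove it.

\end{document}
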